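\documentclass[11pt,a4paper]{article}
\usepackage[british]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\zz}{\mathbb Z}
\newcommand{\rr}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ex}{\operatorname{ex}}

\title{Latin squares have $k$-plexes when $k$ is not small}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Does every Latin square of order $n$ contain a set of cells that uses each row, each column and each symbol exactly $k$ times? Conjectures of Ryser, Rodney and Wanless predict that it does, unless $n$ is even and $k$ is odd. We prove this for all large $n$, provided that $(\log n)^{50}\le k\le n-(\log n)^{50}$. The proof combines a non-uniform random construction with Fourier analysis on a finite abelian group and local adjustments.\\ MSC 2020: 05B15, 05D40.
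\end{abstract}

\section{Introduction}

A \emph{Latin square} of order $n$ is an $n\times n$ array on $n$ symbols in which no row or column repeats a symbol. A \emph{transversal} is a set of $n$ cells with distinct rows, columns and symbols. In 1967, Ryser \cite{Ryser} conjectured that every Latin square of odd order has a transversal. Keevash, Pokrovskiy, Sudakov and Yepremyan \cite{KPSY} found partial transversals of size $n-O(\log n/\log\log n)$ in every Latin square, and Montgomery \cite{Mont} reached $n-1$ for large $n$. For the history of the subject, see the survey of Wanless \cite{survey}.

We study the generalisation in which nothing may be missed, but the multiplicity is larger than one.

\begin{defi}
A \emph{$k$-plex} of a Latin square of order $n$ is a set of cells which contains exactly $k$ cells of each row, of each column and of each symbol. We call $k$ \emph{admissible} if $k$ is even or $n$ is odd.
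\end{defi}

Rodney conjectured that every Latin square of order $n\ge2$ has a $2$-plex. The strong form of the conjecture, due to Rodney and to Wanless (see \cite{Wanless,survey}), asks for $\lfloor n/2\rfloor$ disjoint $2$-plexes. It predicts in particular a $k$-plex for every admissible $k\le n$.

Plexes have been found in special classes of squares. For instance, Vaughan-Lee and Wanless \cite{VW} found $2$-plexes in the tables of soluble groups, and Bowtell and Montgomery \cite{BM} proved that almost every Latin square decomposes into transversals. For arbitrary squares, Pula \cite{Pula} solved the relaxation of the case $k=2$ in which the cells may have negative integer weights. To our knowledge, however, it was open whether every large Latin square has a $k$-plex for even one value $0<k<n$; see the discussion of indivisible plexes in \cite{survey}. We confirm the prediction for all but polylogarithmically many values of $k$.

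\begin{theorem}\label{main}
There is a constant $n_0$ such that every Latin square of order $n\ge n_0$ has a $k$-plex for every admissible $k$ with
\[
(\log n)^{50}\le k\le n-(\log n)^{50}.
\]
\end{theorem}

The parity condition is necessary, by the following extension of an observation of Euler.

\begin{theorem}[Wanless \cite{Wanless}]
If $n$ is even and $k$ is odd, then the addition table of $\zz_n$ has no $k$-plex.
\end{theorem}

Thus, in the range of Theorem~\ref{main}, all Latin squares of order $n$ have a $k$-plex if and only if $k$ is admissible.

\paragraph{Outline}
Our formulation of the problem follows the work of Kov\'acs, Nagy and Szab\'o \cite{KNS} on the no-$(k+1)$-in-line problem. They treat it as a question about subgraphs of $K_{n,n}$, whose extremal case is the following.

\begin{problem}\label{graph}
Given a family $\mathcal M$ of matchings of $K_{n,n}$, find a $k$-regular spanning subgraph with at most $k$ edges in each member of $\mathcal M$.
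\end{problem}

Their idea is to use a random set with non-uniform probabilities which satisfies the tight constraints exactly and leaves a reserve on all the others. A union bound works once $k$ is logarithmic, and the reserve then pays for local adjustments.

A $k$-plex is a solution of Problem~\ref{graph} when $\mathcal M$ is a $1$-factorisation. Here every constraint is tight, but our proof loosely resembles theirs in that it also leaves a reserve. We set aside a few rows, columns and symbols, called dead lines, and a few further cells. All divisibility obstructions in the remaining part are recorded by an abelian group $G$ of order at most $3n^2$. We then choose a random set with exactly $k$ cells on each dead line and $o(k)$ cells on the other lines. Its probabilities come from averaging Pula's signed solutions, and they are designed so that the obstruction in $G$ can be made to vanish.

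The reserve is filled by rounding a fractional solution, and local adjustments reduce the error to one surplus and one deficit. An absorber prepared in advance removes these. The adjustments are in the spirit of the alternating paths of \cite{KPSY}. The use of small switchings to deal with hidden algebraic structure in a Latin square is due to Montgomery \cite{Mont}. We do not need the results of either paper.

Section~\ref{sec:prelim} contains the notation and the tools, including the group $G$. The random construction is given in Section~\ref{sec:random}, the adjustments in Section~\ref{sec:adjust}, and the absorber in Section~\ref{sec:absorb}. Section~\ref{sec:end} mentions what remains open.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We fix a Latin square of sufficiently large order $n$ and write $\la=\log n$ for the natural logarithm. Rows, columns and symbols are all called \emph{lines}. They form three \emph{classes}, which we order cyclically. A \emph{cell} is regarded as the set of its three lines, so two lines of different classes lie in exactly one common cell.

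We identify lines and cells with unit vectors, and sets with their indicator vectors. The sum of all lines is $\one$. The linear map $\partial$ sends a cell to the sum of its three lines. Hence $M$ is a $k$-plex if and only if $\partial M=k\one$. A vector indexed by the lines is \emph{balanced} if it has the same sum on the three classes. Vectors are integral unless stated otherwise. A \emph{difference} is a vector $x-x'$, where $x,x'$ are lines of the same class, possibly equal. A \emph{signed set} is a vector $\sigma$ indexed by the cells with entries in $\{0,\pm1\}$. Its size $|\sigma|$, disjointness and containment refer to the support.

For a nonempty set $H$ of cells, let $V(H)$ be the set of lines it meets. We call $H$ \emph{$\eps$-dense} if each line of $V(H)$ has at least $(1-\eps)n$ cells in $H$. Then $V(H)$ misses at most $\eps n$ lines of each class. Let $\Lambda(H)$ be the integer span of $\{\partial e:e\in H\}$, and put
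\[
G(H)=\{\text{balanced vectors supported on }V(H)\}/\Lambda(H).
\]

For $t\in\rr/\zz$, let $\|t\|$ be the distance of $t$ from $0$, and let $\ex(t)=\exp(2\pi\mathrm it)$. An event holds \emph{with very high probability} (w.v.h.p.) if it fails with probability $\exp(-\Omega(\la^2))$. We take union bounds over $n^{O(1)}$ such events without comment.

\subsection{Tools}

\subsubsection{Concentration and rounding}

All our concentration estimates follow from Bernstein's inequality in the form below.

\begin{lemma}\label{bern}
Let $X$ be a sum of independent random variables $X_i$ with $|X_i|\le b$ and $\sum\EE|X_i|\le\mu$. Then $\PP(|X-\EE X|\ge t)\le2\exp\bigl(-t^2/(2b\mu+2bt)\bigr)$.
\end{lemma}

Since every cell lies on three lines, the Beck--Fiala theorem \cite{BF} gives the following.

\begin{lemma}\label{bf}
For every $g\colon H\to[0,1]$ there is a set $M\subseteq H$ with $\|\partial M-\partial g\|_\infty\le3$.
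\end{lemma}

\subsubsection{Differences and the group of a dense set}

Let $x-x'$ be a nonzero difference and let $y$ be a line of the next class. The cells $e=\{x,y,z\}$ and $e'=\{x',y,z'\}$ satisfy
\begin{equation}\label{conv}
x-x'=(z'-z)+\partial(e-e').
\end{equation}
We call this the \emph{conversion} of $x-x'$ into $z'-z$ through $y$. Here $z\ne z'$, and both are injective functions of $y$.

\begin{lemma}[Reduction]\label{reduce}
Let $H$ be $\frac1{100}$-dense, let $b$ be a balanced vector on $V(H)$ with $\|b\|_1\le6$, and let $X$ be a set of at most $\sqrt n$ cells. Then $b-\partial\sigma$ is a difference for some signed set $\sigma\subseteq H\setminus X$ with $|\sigma|\le50$. Consequently, every element of $G(H)$ is represented by a difference, and $|G(H)|\le3n^2\le2^{3\la}$.
\end{lemma}

\begin{proof}
After using at most two cells, the class sums of $b$ are zero and $b$ is a sum of at most six differences. It therefore suffices to merge two nonzero differences $x-x'$ and $p-p'$ using at most eight new cells.

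By at most two conversions, we may assume that $p,p'$ lie in the class following that of $x$. Convert $x-x'$ into $z'-z$ through some $y\notin\{p,p'\}$. The cells $\{z',p,v\}$ and $\{z,p',v'\}$ then replace $z'-z+p-p'$ by $v'-v$. These four cells are distinct, and as $y$ varies, each of them runs injectively through a fixed line of $V(H)$. Hence for most $y$ they are unused cells of $H\setminus X$. The same applies to the preliminary conversions.

For the last assertion, write a balanced vector as a sum of differences and vectors $\pm\partial e$, and reduce after adding each term.
\end{proof}

A \emph{trim} of $H$ is obtained by deleting at most $n/(2\la^2)$ lines with all their cells, and at most $n/(2\la^2)$ further cells on each remaining line.

\begin{lemma}[A stable set]\label{stable}
There is a $(3/\la)$-dense set $H$ such that $\Lambda(H')=\Lambda(H)\cap\zz^{V(H')}$ for every trim $H'$ of $H$.
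\end{lemma}

\begin{proof}
Start with all cells, and replace $H$ by a trim $H'$ violating the equality as long as there is one. After $i$ steps the set is $(i/\la^2)$-dense. While $i\le4\la$, every difference on $V(H)$ can be converted inside $H$ into one on $V(H')$. So the natural map $G(H')\to G(H)$ is surjective. It is not injective, and hence the order of the group at least doubles. By Lemma~\ref{reduce}, there are at most $3\la$ steps.
\end{proof}

\begin{lemma}[Short steps]\label{steps}
Let $H$ be $\frac1{100}$-dense and let $\om\in\Lambda(H)$ be a difference. There are differences $\om=\om_0,\om_1,\dots,\om_j=0$ such that $\om_{i-1}-\om_i=\partial\sigma_i$ for signed sets $\sigma_i\subseteq H$ of size at most $250$.
\end{lemma}

\begin{proof}
All vectors in this proof are supported on $V(H)$ or $H$. Say that $b$ \emph{reduces} to a difference $\om$ via $\sigma$ if $b-\om=\partial\sigma$ and $|\sigma|\le50$. Call two differences $\om,\om'$ \emph{adjacent} if $\om-\om'=\partial(\sigma+\rho)$ for disjoint signed sets with $|\sigma|\le50$, $|\rho|\le200$ and $\|\partial\rho\|_1\le4$. Write $[\om]$ for the component of $\om$. We have to show that $[\om]=[0]$ whenever $\om\in\Lambda(H)$. Taking $\sigma=0$ gives
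\begin{equation}\label{near}
\om-\om'=\partial\rho,\quad|\rho|\le200\quad\Longrightarrow\quad[\om]=[\om'].
\end{equation}

For balanced $g$ with $\|g\|_1\le4$, define $\phi_g[\om]=[\om_1]$, where $\om+g$ reduces to $\om_1$. Two reductions of $\om+g$ give the same component, since each can be compared by \eqref{near} with a third one disjoint from both. Next let $\om,\om'$ be adjacent by means of $\sigma,\rho$. Reduce $\om+g$ to $\om_1$, then $\om'+g$ to $\om_2$, and then $\om_1-\partial\rho$ to $\om_3$. Do so via sets $\sigma_1,\sigma_2,\sigma_3$ disjoint from each other and from $\sigma,\rho$. Then
\[
\om_1-\om_3=\partial(\sigma_3+\rho),\qquad \om_3-\om_2=\partial(\sigma-\sigma_1+\sigma_2-\sigma_3).
\]
Thus $[\om_1]=[\om_3]=[\om_2]$, and $\phi_g$ is well defined. Three disjoint reductions and \eqref{near} show that $\phi_g\phi_h=\phi_{g+h}$ whenever $g,h,g+h$ have norm at most $4$. Moreover, $\phi_0$ and $\phi_{\partial e}$ are the identity for $e\in H$.

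Fix $e_0\in H$, and let $x_0$ denote the line of $e_0$ in the class of $x$. The vector $\partial e_0$ and the nonzero vectors $x-x_0$ form a basis of the balanced vectors. The corresponding maps $\phi$ are commuting permutations, so they define an action of the balanced vectors on the components. A difference $\om$ acts as $\phi_\om$. The vector $\partial e$ acts as $\phi_{\partial e}$, because it arises from $\partial e_0$ by adding basis vectors with all partial sums of norm $3$. Hence $\Lambda(H)$ acts trivially, and $[\om]=\phi_\om[0]=[0]$ for $\om\in\Lambda(H)$.
\end{proof}

\section{Proof of Theorem~\ref{main}}

The complement of a $k$-plex is an $(n-k)$-plex, so we assume that $k$ is admissible and $\la^{50}\le k\le n/2$. Fix $H$ as in Lemma~\ref{stable}, put $G=G(H)$, and let $E$ be the set of cells outside $H$. The lines of $V(H)$ are \emph{live} and the others are \emph{dead}. There are $O(n/\la)$ dead lines, and each live line has $O(n/\la)$ cells in $E$. A cell is \emph{simple} if it lies on exactly one dead line. All but $O(n/\la)$ cells of a dead line are simple.

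\subsection{A non-uniform random construction}\label{sec:random}

Here we deal with the dead lines and with divisibility at the same time.

\begin{prop}\label{start}
There is a set $M_1\subseteq E$ with exactly $k$ cells on every dead line and $o(k)$ cells on every live line, such that $\partial M_1-k\one\in\Lambda(H)$.
\end{prop}

\subsubsection{Choosing the probabilities}

For $c\in H$, let the \emph{cross} $K(c)$ consist of the cells of $E$ that share a line with $c$. Summing $\partial e$ over each of the three lines of $c$ gives $n\partial c+2\cdot\one$. This is the identity behind the signed solutions of \cite{Pula}. It yields
\begin{equation}\label{cross}
\partial K(c)-2\cdot\one\in\Lambda(H).
\end{equation}
In particular, $K(c)$ has exactly two cells on every dead line.

A \emph{character} is a homomorphism $\chi\colon G\to\rr/\zz$. There are $|G|\le3n^2$ of them. Let $\Gamma$ be the image of $\chi$. Fix one cell $e_0\in H$ for all characters, and put $\theta(x)=\chi(x-x_0)$ for live $x$, with $x_0$ as in the proof of Lemma~\ref{steps}. Extended linearly, $\theta$ agrees with $\chi$ on balanced vectors supported on the live lines. Give $\theta$ values in $\Gamma$ on the dead lines so that $\sum_e\|\theta(\partial e)\|$ is minimal. Let $w(e)\in(-\frac12,\frac12]$ represent $\theta(\partial e)$, and extend $w$ linearly. It vanishes on $H$. We suppress the dependence of $\Gamma,\theta,w$ on $\chi$.

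For every dead line $x$ and every $\alpha\in\Gamma$,
\begin{equation}\label{far}
\text{at least $n/4$ cells $e$ of $x$ satisfy }\|w(e)-\alpha\|\ge\|\alpha\|/4.
\end{equation}
Otherwise, subtracting $\alpha$ from $\theta(x)$ would lower more than $3n/4$ terms of the minimised sum by more than $\|\alpha\|/2$ each, and raise fewer than $n/4$ terms by at most $\|\alpha\|$ each.

Put $N_\chi(c)=\sum_{e\in K(c)}|w(e)|$.

\begin{lemma}\label{clean}
There is $H_0\subseteq H$ of size $(1-o(1))n^2$ with the following property. If the average of $N_\chi$ on $H_0$ is at most $\la^{-40}$, then its maximum on $H_0$ is at most $\la^{-18}$.
\end{lemma}

\begin{proof}
Let $\zeta=\la^{-20}$ and start with $H_0=H$. Whenever a character $\chi_i$ violates the statement, delete all $c$ with $N_{\chi_i}(c)>\zeta$. This removes at most a $\zeta$-fraction of $H_0$. We claim that for $i\le4\la$ there is no relation $\chi_i=\sum_{j<i}a_j\chi_j$ with $a_j\in\{0,\pm1\}$. The subset sums of the chosen characters are then distinct, so there are at most $3\la$ steps, as required.

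Suppose that such a relation holds, and consider $H_0$ just before step $i$. With $\theta_j$ belonging to $\chi_j$, the function $\eta=\theta_i-\sum a_j\theta_j$ vanishes on the live lines. The average of $\sum_{e\in K(c)}\|\eta(\partial e)\|$ over $c\in H_0$ is at most $i\zeta$. A cell lies in at most $3n$ crosses, so on any dead line the average number of simple cells of $K(c)$ is $2-o(1)$. Hence $\sum_{x\text{ dead}}\|\eta(x)\|\le i\zeta$. But now $N_{\chi_i}(c)\le(i-1)\zeta+2i\zeta\le\la^{-18}$ for all $c\in H_0$, a contradiction.
\end{proof}

Our probabilities are
\[
f(e)=\frac k2\cdot\frac{|\{c\in H_0:e\in K(c)\}|}{|H_0|}\qquad(e\in E).
\]
If $e$ has $j$ live lines, then $f(e)\le(1+o(1))jk/(2n)$. In particular $f\le\frac34+o(1)$. The sum of $f$ is $O(k/\la)$ on a live line. It is exactly $k$ on a dead line, where the non-simple cells contribute $o(k)$.

Call $\chi$ \emph{major} if $\sum_ef(e)|w(e)|\le\la^6$, and \emph{minor} otherwise. The next lemma says that $f$ gives the correct mean for every major character. It is the only place where admissibility is used.

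\begin{lemma}[The expected value]\label{mean}
If $\chi$ is major, then $|w|\le\la^{-18}$ on the support of $f$, and $w(f)\equiv k\theta(\one)\pmod1$.
\end{lemma}

\begin{proof}
The average of $N_\chi$ on $H_0$ is at most $2\la^6/k\le\la^{-40}$. So $N_\chi\le\xi:=\la^{-18}$ on $H_0$, which gives the first claim. By \eqref{cross}, we have $w(K(c))\equiv2\theta(\one)$. Thus $w(K(c))$ has the same value $\nu\in[-\xi,\xi]$ for all $c\in H_0$, and $w(f)=k\nu/2$. This settles the case of even $k$.

Now let $n$ be odd. As $\theta(\one)$ is $\nu/2$ or $\nu/2+1/2$, it suffices to prove that $\|\theta(\one)\|\le12\xi$. Let $S$ be the class of symbols. By symmetry, we only need $\|\theta(S)\|\le4\xi$.

All but $o(n)$ rows meet $H_0$, and the sum of $|w|$ on such a row is at most $\xi$. By Lemma~\ref{reduce} and at most three conversions, every $\gamma\in\Gamma$ equals $\theta(r)-\theta(r')$ for two such rows. Comparing these rows column by column gives a permutation $\pi$ of $S$ with
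\begin{equation}\label{shift}
\sum_{s\in S}\|\theta(\pi s)-\theta(s)-\gamma\|\le2\xi.
\end{equation}
Hence $\|n\gamma\|\le2\xi$ for all $\gamma\in\Gamma$. The subgroup $n\Gamma$ is therefore trivial, and $|\Gamma|$ is odd.

Let $h(a)\in(-\frac12,\frac12)$ represent $a\in\Gamma$, and put $\Phi(a)=\sum_{s\in S}h(\theta(s)+a)$. For uniformly random $a\in\Gamma$ we have $\EE\Phi(a)=0$, and $\EE|h(a+t)-h(a)|\le2\|t\|$ for every $t\in\Gamma$. So \eqref{shift} gives $\EE|\Phi(a+\gamma)-\Phi(a)|\le4\xi$. Averaging over $\gamma$, we get $\EE|\Phi(a)|\le4\xi$. Since $\Phi(a)\equiv\theta(S)+na=\theta(S)$ for every $a$, the claim follows.
\end{proof}

\subsubsection{The random set and its switches}

A \emph{switch} is a pair $\tau=(I,I')$ of disjoint sets of cells, its \emph{sides}, which have equally many cells on each dead line. Let $\Delta(\tau)\in G$ be the class of $\partial I-\partial I'$. Put $v(\tau)=w(I)-w(I')$, so that $v(\tau)\equiv\chi(\Delta(\tau))$. We extend $\Delta$ and $v$ additively to sets of switches. Let $k_1=\lfloor k/10\rfloor$.

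\begin{lemma}\label{switch}
There are disjoint sets $Y_0,Y\subseteq E$ and a partition of $Y$ into switches with the following properties.
\begin{enumerate}
\item[(a)] Every dead line has $k-k_1$ cells in $Y_0$ and $2k_1$ cells in $Y$. Every live line has $o(k)$ cells in $Y_0\cup Y$.
\item[(b)] For major $\chi$, we have $\max_\tau|v(\tau)|\le3\la^{-18}$, $\sum_\tau|v(\tau)|\le\la^6$, and $w(Y_0)+\frac12w(Y)=w(f)+O(\la^{-5})$.
\item[(c)] For minor $\chi$, we have $\sum_\tau\|v(\tau)\|\ge10^{-6}\la^6$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $g=(2k_1/k)f$ and $g_0=(1-k_1/k)f$. Give the cells in the support of $f$ independent uniform labels $U_e\in[0,1]$. Put a non-simple cell into $Y$ if $U_e\le g(e)$. On each dead line, add simple cells in increasing order of $U_e/g(e)$ until the line has $2k_1$ cells. Simple cells carry almost all of the weight of the line, and $k\ge\la^{50}$. So w.v.h.p.\ this is possible and
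\[
Y^-\subseteq Y\subseteq Y^+,\qquad\text{where }Y^\pm=\{e:U_e\le(1\pm\la^{-11})g(e)\}.
\]
Define $Y_0$ in the same way from $g_0$, the labels $1-U_e$ and the degree $k-k_1$. As $g+g_0\le1.1f<0.9$, the two sets are w.v.h.p.\ disjoint and satisfy (a).

Let $\chi$ be major. Apply Lemma~\ref{bern} with $b=\la^{-18}$, $\mu=2\la^6$ and $t=\la^{-5}$ to the sums of the positive and negative parts of $w$ over $Y^\pm$. W.v.h.p.\ we obtain $w(Y)=w(g)+O(\la^{-5})$ and $\sum_{e\in Y}|w(e)|\le\la^6$. Likewise $w(Y_0)=w(g_0)+O(\la^{-5})$. Our switches will have at most three cells, so (b) follows.

Call $e\in Y$ a \emph{leader} if it is non-simple or $U_e\le g(e)/100$. W.v.h.p.\ at most $2\%$ of the cells of $Y$ on each dead line are leaders. Also w.v.h.p., for every minor $\chi$, the sum of $|w|$ over the leaders is at least $10^{-3}\la^6$. The cells in \eqref{far} have $f$-weight at least $(\frac14-o(1))k$, because $f\le(1+o(1))k/n$ on a dead line. So w.v.h.p.\ they form at least $24\%$ of the cells of $Y$ on $x$, for all $\chi,x,\alpha$. Fix labels with all these properties.

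Process the leaders one by one. For each dead line of a leader $e$, choose a uniformly random unused non-leader of $Y$ on that line as a partner of $e$. The two sides of the switch of $e$ are $\{e\}$ and its set of partners, which may be empty. An even number of simple cells remain on every dead line, and we pair them into switches arbitrarily.

Given the past and any $\alpha\in\Gamma$, a new partner satisfies the inequality in \eqref{far} with probability at least $1/5$. Using this at most twice, the switch of $e$ has $\|v\|\ge|w(e)|/16$ with conditional probability at least $1/25$. Comparison with independent trials shows that (c) holds w.v.h.p.
\end{proof}

\subsubsection{Choosing the sides}

The union $M$ of $Y_0$ and one side of each switch has the degrees required in Proposition~\ref{start}. It remains to make the class $d(M)\in G$ of $\partial M-k\one$ vanish. We use a variant of Bogolyubov's positivity argument (see \cite{TV}).

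\begin{proof}[Proof of Proposition~\ref{start}]
For each minor $\chi$, represent the values $\chi(\Delta(\tau))$ in $(-\frac12,\frac12]$. List the switches with positive value or those with negative value, whichever have the larger sum of $\|v\|$. Let $\mathcal T$ consist of the empty set and all initial segments of all these lists. Then $|\mathcal T|=n^{O(1)}$.

Put $m=2\lceil2\la\rceil$ and $J=\lceil\la^3\rceil$. Distribute the switches independently and uniformly among blocks $B_{i,j}$, where $1\le i\le m$ and $1\le j\le J$. Define $M^0$ by taking the side $I'$ in $B_{i,j}$ if $i$ is even, and the side $I$ if $i$ is odd. Reversing the choice for $\tau\in B_{i,j}$ adds $(-1)^i\Delta(\tau)$ to $d(M^0)$. By Lemmas~\ref{bern}, \ref{mean} and \ref{switch}, we can fix the blocks so that the following hold.
\begin{enumerate}
\item[(i)] If $\chi$ is major, then $\|\chi(d(M^0))\|=O(\la^{-5})$, and for all $T\in\mathcal T$ and all blocks, $v(T\cap B_{i,j})=v(T)/(mJ)+O(\la^{-5})$.
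\item[(ii)] If $\chi$ is minor, then for each block some $T\in\mathcal T$ has $\|v(T\cap B_{i,j})\|\ge1/4$.
\end{enumerate}
For (i), note that $w(M^0)$ differs from $w(Y_0)+\frac12w(Y)$ by a sum of the numbers $\frac12v(\tau)$ with independent uniform signs. For (ii), the list of $\chi$ has total $\|v\|$-weight $\Omega(\la^2)$ in each block w.v.h.p. The partial sums of these weights grow in steps of at most $\frac12$, so one of them lies in $[\frac14,\frac34]$.

Consider the sets
\[
S_j=\bigl\{\bigl(\Delta(T\cap B_{i,j})\bigr)_{i=1}^m:T\in\mathcal T\bigr\}\subseteq G^m,
\]
each of which contains $0$. Since $1.1^J>|G|^m$, there is $0\le j<J$ such that the sumset $A=S_1+\dots+S_j$ satisfies $|A+S_{j+1}|\le1.1|A|$. For every $a\in A$, fix sets $T_1(a),\dots,T_j(a)\in\mathcal T$ representing it. Put
\[
\varphi_i(\chi)=\EE_{a\in A}\ex(\chi(a_i)).
\]
If $s\in S_{j+1}$, then $|(A+s)\setminus A|\le0.1|A|$, and so $|1-\ex(\chi(s_i))|\cdot|\varphi_i(\chi)|\le0.2$. By (ii), every minor $\chi$ has $|\varphi_i(\chi)|\le\frac12$ for all $i$. By (i), every major $\chi$ has $\varphi_i(\chi)=\varphi_1(\chi)+O(\la^{-2})$ for all $i$.

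Choose $a^{(1)},\dots,a^{(m)}\in A$ independently and uniformly. Obtain $M$ from $M^0$ by reversing the switches in $T_l(a^{(i)})\cap B_{i,l}$ for all $i\le m$ and $l\le j$. Then $d(M)=d(M^0)+\sum_i(-1)^ia^{(i)}_i$, and Fourier inversion gives
\[
|G|\cdot\PP(d(M)=0)=\sum_\chi\ex\bigl(\chi(d(M^0))\bigr)\prod_{i\text{ even}}\varphi_i(\chi)\prod_{i\text{ odd}}\overline{\varphi_i(\chi)}.
\]
If $\chi$ is minor or $|\varphi_1(\chi)|\le\frac14$, then its term has modulus at most $2^{-m}$. Every other term has argument $O(m\la^{-2})=o(1)$, and hence positive real part. The trivial character contributes $1$. The sum is therefore at least $1-3n^22^{-m}>0$, and any outcome with $d(M)=0$ can serve as $M_1$.
\end{proof}

\subsection{Local adjustments}\label{sec:adjust}

From now on we only change cells of $H$. A \emph{state} is an ordered pair $(u,x)$ of distinct live lines. It stands for a surplus on $u$, called a \emph{token}, and a deficit on $x$, called a \emph{hole}. Let $y$ range over the class containing neither $u$ nor $x$, or over the next class if $u,x$ are in the same class. The cells $e=\{u,y,z\}$ and $e'=\{x,y,u'\}$ satisfy
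\[
u-x+\partial(e'-e)=u'-z.
\]
So removing $e$ and adding $e'$ leads to the state $(u',z)$. If $u$ and $x$ lie in different classes, then the token and the hole both stay in their classes. Otherwise $u'$ and $z$ again lie in a common class.

Given disjoint sets $F,P\subseteq H$, we call this exchange a \emph{move} if $e\in F$ and $e'\in P$. It \emph{meets} a set $W$ of lines if $W$ contains $y$, $z$ or $u'$. A \emph{walk} is a sequence of consecutive moves using no cell twice. States are \emph{independent} if their tokens are distinct lines of one class and their holes are distinct lines of one class. Put $D=\la^5$ and $\beta=10^{-3}\la^{-3}$.

\begin{lemma}\label{flex}
There are disjoint sets $F_1,P_1,F_2,P_2\subseteq H$, with $O(\la^8)$ cells of $F_i$ and $O(n/\la^3)$ cells of $P_i$ on each line, such that the following hold for both pairs $(F_i,P_i)$.
\begin{enumerate}
\item[(F1)] Every state has at least $D/2$ moves.
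\item[(F2)] Let $j\le\beta n/4$ and $|W|\le4j$. Any $j$ states whose tokens are distinct lines of one class have in total at most $Dj/20$ moves meeting $W$.
\item[(F3)] Let $j\ge\beta n/4$ and $|W|\le0.7n$. Any $j$ independent states with tokens and holes in different classes have in total at least $Dj/20$ moves not meeting $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Independently assign each cell of $H$ to at most one of the four sets, choosing each $F_i$ with probability $\la^8/n$ and each $P_i$ with probability $\la^{-3}$. A state has $(1-o(1))n$ choices of $y$ for which $e,e'$ are distinct cells of $H$. These give moves independently with probability $D/n$. So the degree bounds and (F1) hold w.v.h.p.

In (F2), there are at most $3|W|j$ possible cells $e$, and they are distinct. The expected number of them in $F_i$ is at most $0.003Dj$.

In (F3), the lines $y,z,u'$ lie in three different classes. So at least $(0.3-o(1))nj$ possible moves do not meet $W$. By the independence of the states, a cell occurs at most once as $e$ and at most once as $e'$. We can therefore select $0.09nj$ possible moves with pairwise disjoint cells, and the expected number of moves among them is $0.09Dj$.

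In both cases the failure probability is $\exp(-\Omega(Dj))$. This beats the number of choices, which is $n^{O(j)}$ in (F2) and $2^{3n}n^{O(j)}$ in (F3).
\end{proof}

Fix one of the two pairs. Call a set $Z$ of at most $\beta n$ lines \emph{closed} if every state with token outside $Z$ has at most $D/10$ moves meeting $Z$.

\begin{lemma}[Reachable states]\label{reach}
Let $Z$ be closed, and let $X$ be a set of cells with at most $D/200$ on each line. Start from a state $(u,x)$ with $u\notin Z$, and consider the walks of length at most $2\la$ which use no cell of $X$ and do not meet $Z$. They reach at least $\beta n/4$ states. If $u,x$ lie in different classes, then they reach more than $0.6n$ positions of the token, and more than $0.6n$ positions of the hole.
\end{lemma}

\begin{proof}
At the end of such a walk, at most $D/50$ moves use a cell of $X$ or of the walk. By (F1), at least $D/3$ moves are \emph{usable}, meaning that they avoid these cells and do not meet $Z$.

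Suppose that we have walks to $j\le\beta n/4$ independent states. Regard the results of their usable moves as edges of a bipartite graph between tokens and holes. By (F2), this graph has no vertex cover of size less than $2j$. K\H onig's theorem gives $2j$ independent states. In at most $\log_2n$ steps, we thus obtain $j>\beta n/4$ independent states.

If $u,x$ lie in different classes, make one more move. Suppose that the resulting tokens, or the resulting holes, form a set $W$ of size at most $0.6n$. By (F3), at least $Dj/20$ moves do not meet $W\cup Z$. At most $Dj/50$ of them are unusable, which is a contradiction.
\end{proof}

\begin{prop}[Adjusting the degrees]\label{adjust}
Let $M$ contain $F_2$ and be disjoint from $P_2$. Suppose that $M$ has $k$ cells on every dead line, and between $k-7$ and $k$ cells on every live line. Then $M$ can be changed inside $F_2\cup P_2$ so that $\partial M-k\one$ becomes a difference.
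\end{prop}

\begin{proof}
We record $\partial M-k\one$ as a list of tokens and holes. Initially there are no tokens, and each class has the same number $q\le7n$ of holes. We may assume $q\ge1$. We work in $q$ rounds, each of which changes $O(\la)$ cells. No cell is changed twice, and $X$ denotes the set of cells changed so far.

\smallskip\noindent\emph{The closed set.}
At the start of a round, let $Z_0$ be the set of lines with at least $D/500$ cells in $X$. Then $j:=|Z_0|=O(n/\la^4)\le\beta n/4$. Starting from $Z=Z_0$, add a line $u$ to $Z$ whenever some state $(u,x)$ has more than $D/10$ moves meeting $Z$. If $j=0$, nothing is added. Otherwise fewer than $3j$ lines are added, because $j$ of the first $3j$ would lie in one class and contradict (F2). So we obtain a closed set $Z$, which we keep for the round.

During the round, tokens and new holes will lie outside $Z$. A cell on a line of $Z$ will change only when a move fills a hole on that line. When a line first enters $Z_0$, it has at most $D/500+O(\la)$ changed cells, and its number of holes exceeds this by at most $7$. Hence $X$ never has more than $D/200$ cells on a line, and Lemma~\ref{reach} applies throughout.

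\smallskip\noindent\emph{Three operations.}
We can \emph{create} a token in each class. To do so, take a state with both lines outside $Z$, and add only the cell $e'$ of a usable move. We can also \emph{release} a token, by removing only the cell $e$ of a usable move. This replaces the token by a hole in each of the other two classes.

Finally, we can \emph{cancel} a token $u$ against a hole $t$ of the same class, provided that there are a token $p$ and a hole $x$ outside this class. Indeed, by Lemma~\ref{reach} there are a walk from $(u,x)$ with tokens $u_0,\dots,u_a$ and a walk from $(p,t)$ with holes $t_0,\dots,t_b$ such that $u_a=t_b$. Choose them with $a+b$ minimal. A cell removed by both walks would give $u_i=t_l$ with $i<a$. A cell added by both would give $u_i=t_l$ with $l<b$. By minimality the walks share no cell, and we perform both. Then $u$ and $t$ disappear, while $p$ and $x$ move within their classes.

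\smallskip\noindent\emph{A round.}
If each class has at least two holes, create two tokens in each class. Cancel one row token. Then cancel all four column and symbol tokens, using the other row token and a row hole as $p$ and $x$. Release the remaining token. Each class now has one hole fewer than before.

If each class has exactly one hole, create one token in each class, and cancel the column token and the symbol token. A row token and a row hole remain, as required.
\end{proof}

\subsection{Removing the last defect}\label{sec:absorb}

Lemma~\ref{steps} joins a difference in $\Lambda(H)$ to zero, but its steps may overlap or pile up on a few lines. The stability of $H$ lets us avoid this, even for many differences at once.

\begin{prop}[Absorber]\label{absorb}
Let $X\subseteq H$ have $O(n/\la^3)$ cells on each line. Let $Q\subseteq\Lambda(H)$ be a set of nonzero differences such that each line occurs in at most $\la^6$ of them. Then there are disjoint sets $A^+,A^-\subseteq H\setminus X$, with $O(\la^9)$ cells on each line, such that every $\om\in Q$ equals $\partial B^+-\partial B^-$ for some $B^+\subseteq A^+$ and $B^-\subseteq A^-$.
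\end{prop}

\begin{proof}
We grow a tree whose nodes are labelled by differences, with root $0$. A node $\om$ with parent $\om'$ comes with a \emph{link}. This is a signed set $\sigma\subseteq H\setminus X$ with $|\sigma|\le254$ and $\partial\sigma=\om-\om'$. The links are pairwise disjoint, and their cells are called \emph{spent}. Once every member of $Q$ is a node, we let $A^+$ and $A^-$ be the unions of the positive and negative parts of the links. Summing along the path to the root then gives $B^\pm$.

Each node other than the root is declared a \emph{hub} or a \emph{leaf}, and leaves never get children. A hub is \emph{active} while it has fewer than two children. A line is \emph{full} if it occurs in at least $\la^9$ spent cells and nodes altogether. We shall obey the following rules.
\begin{itemize}
\item The leaves are distinct members of $Q$, and a new hub involves no full line.
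\item The parent of a new node is the root or an active hub.
\item A new link meets a full line only if that line occurs in the new node or its parent.
\end{itemize}
Each line then occurs in $O(\la^9)$ nodes, and has $O(\la^9)$ spent cells. As long as the tree has at most $4n\la^6$ nodes, there are $O(n/\la^3)$ full lines. So deleting the full lines, the spent cells and $X$ from $H$ gives a trim $H'$.

For a nonzero difference $\om$ on the live lines, consider the conversions \eqref{conv} in which $e,e'$ are unspent cells of $H\setminus X$ and $y,z,z'$ are not full. Let $N(\om)$ be the set of their results. This set only shrinks as the tree grows, and $|N(\om)|\ge n/2$. Call a difference $\om$ on $V(H')$ \emph{covered} if $\om=0$, or if more than $500$ members of $N(\om)$ lie in the union of the sets $N(\om')$ over the active hubs $\om'$.

\smallskip\noindent\emph{Attaching a node.}
Suppose that $\om-\om_1=\partial\sigma$, where $\om_1$ is covered. Suppose also that $\sigma$ is a signed set of at most $250$ unspent cells of $H\setminus X$, meeting no full line except those of $\om$. We show how to attach $\om$.

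If $\om_1=0$, join $\om$ to the root by $\sigma$. Otherwise, choose an active hub $\om'$ and $z'-z\in N(\om_1)\cap N(\om')$ such that $\sigma$ meets neither $z$ nor $z'$. This is possible since each cell of $\sigma$ excludes at most two members of $N(\om_1)$. Let $e-e'$ and $\bar e-\bar e'$ be the corresponding conversions of $\om_1$ and $\om'$. The cells $e,\bar e$ lie on $z$, and the cells $e',\bar e'$ lie on $z'$. Hence $\sigma+(e-e')-(\bar e-\bar e')$ is a signed set, and it links $\om$ to $\om'$.

\smallskip\noindent\emph{Growing the tree.}
If some difference in $\Lambda(H')$ is not covered, then Lemma~\ref{steps} gives a step in $H'$ from an uncovered difference $\om$ to a covered one. Attach $\om$ as a hub. Otherwise, take $\om\in Q$ which is not yet a leaf, and any $\om_1\in N(\om)$. By stability, $\om_1\in\Lambda(H)\cap\zz^{V(H')}=\Lambda(H')$. So $\om_1$ is covered, and we attach $\om$ as a leaf.

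Each hub was uncovered when it was created. Thus, for an active hub $\om$, at most $500$ members of $N(\om)$ belong to the sets of the older active hubs. There are at most $3n^2$ differences, so there are at most $7n$ active hubs. If $L$ is the number of nodes other than the root, then at most $L/2$ hubs are inactive. Therefore $L\le|Q|+7n+L/2$, which gives $L\le3n\la^6+14n$. The bound $4n\la^6$ is never reached, so the process ends with all of $Q$ in the tree.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $M_1$ from Proposition~\ref{start} and the four sets from Lemma~\ref{flex}.

\smallskip\noindent\emph{Preparing the absorber.}
Apply Lemma~\ref{reach} to $(F_1,P_1)$, with no forbidden lines or cells. From every nonzero difference on the live lines, walks lead to at least $\beta n/4$ such differences. Select each nonzero difference on the live lines independently with probability $\la^5/n$. W.v.h.p.\ the selected set $Q_0$ meets all these reachable sets, and each line occurs in at most $\la^6$ of its members. Fix such a $Q_0$. Let $A^\pm$ be given by Proposition~\ref{absorb} for $Q=Q_0\cap\Lambda(H)$ and $X=F_1\cup P_1\cup F_2\cup P_2$.

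\smallskip\noindent\emph{Filling the reserve.}
Put
\[
M_2=M_1\cup F_1\cup F_2\cup A^+,\qquad H^*=H\setminus(X\cup A^+\cup A^-).
\]
Every live line has $(1-o(1))n$ cells in $H^*$. The balanced vector $b_0=k\one-\partial M_2$ vanishes on the dead lines, and its other entries lie between $(1-o(1))k$ and $k$.

Let $b$ be any real balanced vector supported on the live lines, with class sum $a$. The weights
\[
g_b(e)=\frac1n\sum_{x\in e}b(x)-\frac{2a}{n^2}
\]
on all cells satisfy $\partial g_b=b$ and $|g_b|\le5\|b\|_\infty/n$. Let $g_b^*$ be their restriction to $H^*$. The error $b-\partial g_b^*$ is again balanced and supported on the live lines, and its maximum norm is $o(\|b\|_\infty)$. Iterating from $b_0$ and summing the resulting series, we get weights $g$ on $H^*$ with $\partial g=b_0$ and
\[
g(e)=g_{b_0}(e)+o(k/n)=(1+o(1))k/n\in[0,1].
\]
Apply Lemma~\ref{bf} to $(1-4/k)g$, and add the resulting set to $M_2$. This gives a set $M$ with $k$ cells on each dead line, and between $k-7$ and $k$ cells on each live line.

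\smallskip\noindent\emph{The final adjustments.}
By Proposition~\ref{adjust}, we may change $M$ inside $F_2\cup P_2$ so that $\om=\partial M-k\one$ is a difference. If $\om=0$, we are done. Otherwise, $M$ still contains $F_1$ and avoids $P_1$, so a walk in $F_1\cup P_1$ brings $\om$ into $Q_0$.

We have $M\setminus H=M_1$, so $\om\in\Lambda(H)$ by Proposition~\ref{start}. Hence $\om\in Q$, and $\om=\partial B^+-\partial B^-$ as in Proposition~\ref{absorb}. Since $M$ contains $A^+$ and avoids $A^-$, the set $(M\setminus B^+)\cup B^-$ is a $k$-plex.
\end{proof}

\begin{remark}
The exponent $50$ comes from Section~\ref{sec:random}, and we have not tried to optimise it. Given the set $M_1$, the rest of the proof only needs $k/\la^9\to\infty$.
\end{remark}

\section{Concluding remarks}\label{sec:end}

Our argument does not reach the conjectures of Ryser and Rodney themselves, which are the cases $k=1$ and $k=2$. The union bounds over lines and characters already cost a logarithm, and the absorber needs room on every line. In the no-$(k+1)$-in-line problem, the threshold of \cite{KNS} was lowered to a constant by Grebennikov and Kwan \cite{GK}, and then to $3$ for large $n$ by Ghosal, Goenka, Grebennikov, Keevash, Kwan and Pham \cite{GGGKKP}. A natural next step is to replace $(\log n)^{50}$ in Theorem~\ref{main} by an absolute constant. It would also be interesting to know whether every Latin square can be partitioned into plexes of polylogarithmic multiplicity.

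\end{document}
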